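# A short proof of rigidity and equidistribution for random diffeomorphisms near the conservative regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bénard and Zhang considered random walks by $C^2$ diffeomorphisms that are close to a volume-preserving walk with gap, pinching and ergodicity properties. They proved that such a walk has a single atom-free stationary measure, and converges to it from every point with infinite orbit. We give a short proof, in which two identities for entropy under Gaussian noise replace discretized projection theorems and multislicing. It needs only $C^1$ regularity, and uniform expansion of proper subspaces in place of gap, pinching and backward expansion.

## 1. Introduction

Fix a closed connected Riemannian manifold $M$ of dimension $d\ge2$, with normalized volume $\mathrm{vol}$, and a probability measure $\mu$ on its diffeomorphism group. Applying independent maps of law $\mu$ to a point $x$ produces a random walk, whose position at time $n$ has law $\mu^{*n}*\delta_x$. A probability measure $\nu$ on $M$ is *stationary* if $\mu*\nu=\nu$. We write $\Gamma_\mu$ for the group that $\operatorname{supp}\mu$ generates, and $\mathcal P(\mathcal K)$ for the probability measures on a compact set $\mathcal K$ of diffeomorphisms, with the weak-$*$ topology.

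Bénard and Zhang [BZ] found conditions on a volume-preserving $\mu_0\in\mathcal P(\mathcal K)$ under which all $\mu$ in a neighborhood of $\mu_0$ have the following properties.

- **(a) Rigidity.** Exactly one stationary probability measure $\Upsilon_\mu$ has no atoms.
- **(b) Equidistribution.** If the orbit $\Gamma_\mu x$ is infinite, then $\mu^{*n}*\delta_x\to\Upsilon_\mu$.
- **(c) Regularity.** Given $s>0$, one has $\Upsilon_\mu\in H^{-s}(M)$ once the neighborhood is shrunk in terms of $s$.

We reprove their theorem under weaker hypotheses. Our outside inputs are three classical facts about matrices, basic properties of Sobolev norms, and Hennion's quasi-compactness criterion.

*Related works.* The first results of this kind are due to Bourgain–Furman–Lindenstrauss–Mozes [BFLM] on tori and to Benoist–Quint [BQ] on homogeneous spaces. The drift method was carried to surfaces by Brown–Rodriguez Hertz [BRH], and to all dimensions by Brown–Eskin–Filip–Rodriguez Hertz [BEFR1]. For smooth volume-preserving walks that are uniformly expanding in the sense below, [BEFR1] shows that atom-free ergodic stationary measures with no zero exponent are absolutely continuous. The sequel [BEFR2] allows zero exponents, under assumptions on gaps and on stable conditional measures. Frisch–Vigdorovich [FV] have a short proof of rigidity for $\mathrm{SL}_d(\mathbb Z)$ acting on $\mathbb T^d$, which relies on the group structure of the torus.

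The proof in [BZ] follows the scheme of [BFLM] and Bénard–He [BH1, BH2]: positive dimension, then large dimension, then a spectral gap. We keep this scheme. In [BZ] the second phase rests on the projection theorems of Bourgain [Bo] and He [He], together with the subcritical projection and multislicing theorems of [BH2]. (See [OSW] for a simplified proof of Bourgain's theorem.) The third phase rests on an extension, by paracomposition and pseudodifferential estimates, of a theorem of DeWitt–Dolgopyat [DD]. We use none of these results.

The main new part is the second phase, and its ingredients have precedents. Averaging entropy over scales is a standard device in fractal geometry [HS]. Gaussian smoothing and conditional variances are used for self-similar measures by Kittle–Kogler [KiK]. The derivative formulas (5.3) come from information theory [GSV, PP] and also underlie stochastic localization [E]. Lemma 5.3 is a relative of Maxwell's characterization of the Gaussian law. The construction of harmonic objects by barycenters follows Jost [J].

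### 1.1. An example of application

**Corollary 1.1.** *Let $H$ be a connected noncompact simple Lie group with finite center, and $M=H/\Lambda$ a compact quotient by a lattice. Let $\mu_0$ be a compactly supported probability measure on $H$ whose support generates a subgroup with Zariski-dense image in $\operatorname{Ad}H$. For every compact $\mathcal K\subset\mathrm{Diff}^1(M)$ containing the translations by $\operatorname{supp}\mu_0$, properties (a)–(c) hold near $\mu_0$ in $\mathcal P(\mathcal K)$.*

The groups $\mathrm{SO}(2,1)^\circ$ and $\mathrm{SO}(3,1)^\circ$ are treated in [BZ], which also explains why its hypotheses fail for $\mathrm{SL}_3(\mathbb R)$.

### 1.2. Main results

Put $T_\mu f(x)=\int f(gx)\,d\mu(g)$. A volume-preserving $\mu_0$ is *totally ergodic* if no power $T_{\mu_0}^k$, $k\ge1$, fixes a nonconstant function of $L^2(M,\mathrm{vol})$.

For subspaces $V'\subset V\subset T_xM$ and $A=Dg(x)$, let $A_{/V'}:T_xM/V'\to T_{gx}M/AV'$ be the quotient map, and set
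$$\psi(g;V',V)=\log\|A_{/V'}\|-\log\min_{v\in V,\ |v|=1}|Av|.$$

**Definition 1.2** ([BZ]). Let $\{0,d\}\subsetneq J\subset\{0,\dots,d\}$ and $\kappa,\eta>0$.

- $\mu_0$ has a *$(\kappa,J)$-gap* if there is $n$ such that $\int\psi(g;V,V)\,d\mu_0^{*n}<-n\kappa$ whenever $\operatorname{codim}V\in J\setminus\{0,d\}$.
- $\mu_0$ is *$(\eta,J)$-pinched* if there is $n$ such that $\int\psi(g;V',V)\,d\mu_0^{*n}<n\eta$ whenever $\operatorname{codim}V<\operatorname{codim}V'$ are consecutive in $J$.

**Theorem 1.3.** *Let $\mathcal K\subset\mathrm{Diff}^2(M)$ be compact, and let $\mu_0\in\mathcal P(\mathcal K)$ be volume-preserving and totally ergodic. Suppose $\mu_0$ has a $(\kappa,J)$-gap and is $(\eta,J)$-pinched, with $\eta\le\kappa/d^2$. Then (a)–(c) hold near $\mu_0$ in $\mathcal P(\mathcal K)$.*

This contains the main theorem of [BZ]. There the threshold for $\eta$ is not explicit, and $\mu_0^{-1}$ must satisfy an additional expansion bound. We deduce Theorem 1.3 from a more general statement.

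Call a subspace $V$ *proper* if $0<\dim V<d$. Let $\operatorname{Jac}(A|V)$ be the factor by which $A$ multiplies volume in $V$.

**Definition 1.4** ([BEFR1]). The measure $\mu_0$ is *uniformly expanding* if there are $n_0\ge1$ and $\kappa_0>0$ such that
$$\int\log\operatorname{Jac}(Dg(x)|V)\,d\mu_0^{*n_0}(g)\ge\kappa_0\qquad\text{for all }x\text{ and all proper }V\subset T_xM.$$

**Theorem 1.5.** *Let $\mathcal K\subset\mathrm{Diff}^1(M)$ be compact, and let $\mu_0\in\mathcal P(\mathcal K)$ be volume-preserving, totally ergodic and uniformly expanding. Then (a)–(c) hold near $\mu_0$ in $\mathcal P(\mathcal K)$.*

**Remark 1.6.** The second phase of [BZ] is quantitative, while ours uses compactness. Neither proof gives a rate in (b).

### 1.3. Structure of the paper

Section 2 reduces Theorem 1.5 to three propositions, proved in Sections 4, 6 and 7. Section 3 constructs a metric adapted to the walk, and Section 5 contains the entropy identities. Section 8 derives Theorem 1.3 and Corollary 1.1.

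## 2. Notations and strategy

### 2.1. Notations and conventions

The given metric on $M$ is $\sigma_0$, with distance $d_M$. Open balls are written $B_r(x)$. For matrices, $|\cdot|$ is the Hilbert–Schmidt norm, $[S,\Sigma]=S\Sigma-\Sigma S$, and $\Sigma^\circ=\Sigma-\frac1d(\operatorname{tr}\Sigma)\mathrm{Id}$. Constants, and the meaning of "$\mathcal U$ is small", may always depend on $M,\mu_0,\mathcal K$.

A family $\Omega$ of probability measures on $M$ is *$\alpha$-Frostman* if there is $K$ such that $\nu(B_r(x))\le Kr^\alpha$ for all $\nu\in\Omega$, $x\in M$ and $r>0$.

### 2.2. Strategy of proof

**Setting 2.1.** Until the end of Section 7, $\mu_0$ and $\mathcal K$ are as in Theorem 1.5, $\mathcal U$ is a neighborhood of $\mu_0$ in $\mathcal P(\mathcal K)$, and $\mu\in\mathcal U$.

**Phase I.** Nearby points repel each other, which creates positive dimension.

**Proposition 2.2** (Positive dimension). *There is $\alpha>0$ such that the following holds if $\mathcal U$ is small. There are at most countably many finite $\Gamma_\mu$-orbits. If $\Gamma_\mu x$ is infinite, the limit points of $(\mu^{*n}*\delta_x)_n$ form an $\alpha$-Frostman family.*

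**Phase II.** Positive dimension improves to almost full dimension, in the following sense.

**Definition 2.3.** A probability measure $\nu$ is *$(\beta,L)$-spread* if there is a function $0\le u\le e^{\beta L}$ with $\int u\,d\mathrm{vol}\ge\frac12$ such that, for all Lipschitz $f\ge0$,
$$\nu(f)\ge\int fu\,d\mathrm{vol}-e^{-L/2}\operatorname{Lip}(f).$$

**Proposition 2.4** (Large dimension). *Let $\alpha,\beta>0$, and let $\mathcal U$ be small in terms of $\alpha,\beta$. For every $\alpha$-Frostman family $\Omega$ and every large enough $L$, there is $n$ such that $\mu^{*n}*\nu$ is $(\beta,L)$-spread for all $\nu\in\Omega$.*

Here is the idea. After averaging over scales, the entropy of a measure is a convex function of the metric used to compute it. In a metric that is harmonic for the walk, entropy therefore increases. Since it is bounded, the convexity must usually be nearly degenerate. This forces the measure to look locally like Lebesgue measure or like a point mass, and repulsion excludes the point mass.

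**Phase III.** A spectral gap turns large dimension into a lower bound.

**Proposition 2.5.** *There are $\beta,a>0$ such that, if $\mathcal U$ is small, $\mu$ has an atom-free stationary probability measure $\Upsilon_\mu$ with the following property. If $\nu_L$ is $(\beta,L)$-spread for every large $L$, then for all smooth $f\ge0$,*
$$\liminf_{L\to\infty}\ (\mu^{*\lfloor aL\rfloor}*\nu_L)(f)\ge\tfrac12\Upsilon_\mu(f).$$
*Moreover, $\Upsilon_\mu\in H^{-s}(M)$ if $\mathcal U$ is small in terms of $s>0$.*

*Proof of Theorem 1.5.* Take $\alpha$ from Proposition 2.2 and $\beta,a$ from Proposition 2.5. Let $\mathcal U$ be small enough for all three propositions.

Let $\Omega$ be any $\alpha$-Frostman family with $\Omega\subset\mu*\Omega$. By Proposition 2.4, its members are $(\beta,L)$-spread for all large $L$. Each $\nu\in\Omega$ equals $\mu^{*\lfloor aL\rfloor}*\nu_L$ for some $\nu_L\in\Omega$, so $\nu\ge\frac12\Upsilon_\mu$. Hence $\Omega'=\{2\nu-\Upsilon_\mu:\nu\in\Omega\}$ is again an $\alpha$-Frostman family of probability measures, and $\Omega'\subset\mu*\Omega'$. By induction, $\Upsilon_\mu+2^j(\nu-\Upsilon_\mu)$ is a probability measure for every $j$. Thus $\nu=\Upsilon_\mu$.

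If $\Gamma_\mu x$ is infinite, the limit points of $\mu^{*n}*\delta_x$ form such a family, which proves (b). An atom-free stationary measure $\nu$ gives no mass to the countable union of the finite orbits. So $\nu=\int\mu^{*n}*\delta_x\,d\nu(x)\to\Upsilon_\mu$, which proves (a). Property (c) is part of Proposition 2.5. ∎

## 3. Basic properties

### 3.1. Negative moments

**Lemma 3.1.** *There is $s_0\in(0,1)$ such that, for each $s\in(0,s_0]$, some $q<1$ satisfies*
$$\int\operatorname{Jac}(Dg(x)|V)^{-s}\,d\mu_0^{*jn_0}(g)\le q^j\qquad\text{for all }j\ge1,\ x\in M\text{ and proper }V.$$

*Proof.* For $j=1$, apply $e^{-y}\le1-y+y^2$, valid for $|y|\le1$, to $y=s\log\operatorname{Jac}$. The general case follows from the chain rule and independence. ∎

### 3.2. An almost harmonic metric

The inner products on $\mathbb R^d$ with a given volume element form the nonpositively curved space $\mathrm{SL}_d(\mathbb R)/\mathrm{SO}(d)$. The inverse of its exponential map at $\sigma$ is $\log_\sigma\tau=\frac12\log(\sigma^{-1}\tau)$. This is a $\sigma$-symmetric operator of norm $\operatorname{dist}(\sigma,\tau)$. We use three classical facts.

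- **(F1)** The map $\log_\sigma$ is $1$-Lipschitz [Bh, Ch. 6].
- **(F2)** A bounded random point $\tau$ has a barycenter $b(\tau)$, which satisfies $\mathbb E\log_{b(\tau)}\tau=0$. Moreover $\operatorname{dist}(b(\tau),b(\tau'))\le\mathbb E\operatorname{dist}(\tau,\tau')$ [St].
- **(F3)** The eigenvalues $\lambda_i$ and singular values $s_i$ of an invertible matrix satisfy $\sum(\log|\lambda_i|)^2\le\sum(\log s_i)^2$, by Weyl's majorization [W].

Given a metric on $M$, put $S(g,x)=\frac12\log\big(Dg(x)^*Dg(x)\big)$. Thus $Dg(x)$ is $e^{S(g,x)}$ followed by an isometry.

**Proposition 3.2.** *Suppose $n_0=1$. There are an integer $k\ge1$ and a constant $C_0\ge1$ with the following property. For every $\delta>0$, there are a smooth embedding of $M$ in some $\mathbb R^N$ and a neighborhood $\mathcal U_\delta$ of $\mu_0$ such that the induced metric is $C_0$-bi-Lipschitz to $\sigma_0$ and satisfies, for all $\mu\in\mathcal U_\delta$, $x\in M$ and proper $V\subset T_xM$:*

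1. $\big|\int S(g,x)\,d(\mu+k^{-2}\mu^{*k})(g)\big|\le\delta$;
2. $\int|\operatorname{tr}S(g,x)|\,d\mu^{*k}(g)\le\delta$;
3. $\int\log\operatorname{Jac}(e^{S(g,x)}|V)\,d\mu^{*k}(g)\ge1$.

*Proof.* Let $k\ge1$, $\lambda>0$ and $\tilde\mu_0=\mu_0+k^{-2}\mu_0^{*k}$. The continuous metrics on $M$ with the same volume element as $\sigma_0$ form a complete space for the distance $\sup_x\operatorname{dist}$. Volume-preserving $C^1$ diffeomorphisms act on it isometrically. Send $\sigma$ to the pointwise barycenter of the measure $\int\delta_{g^*\sigma}\,d\tilde\mu_0+\lambda\delta_{\sigma_0}$, normalized to have mass one. By (F2) this map is a contraction. Its fixed point $\sigma$ satisfies
$$\int S(g,x)\,d\tilde\mu_0(g)=-\lambda\log_\sigma\sigma_0,\tag{3.1}$$
where $S(g,x)=\log_\sigma g^*\sigma$ is computed in the metric $\sigma$.

We bound $R=\max_x\operatorname{dist}(\sigma,\sigma_0)$ independently of $k$ and $\lambda$. Work at a point $x$ where the maximum is attained. Put $w=\log_\sigma\sigma_0$ and $S_0=\log_\sigma g^*\sigma_0$. By (F1), $|S-S_0|\le R$ and $|S_0-w|\le\operatorname{dist}(g^*\sigma_0,\sigma_0)$. Since $|w|=R$,
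$$2\operatorname{tr}(wS)\ge2\operatorname{tr}(wS_0)-2R^2\ge|S_0|^2-R^2-\operatorname{dist}(g^*\sigma_0,\sigma_0)^2.\tag{3.2}$$

Choose a $\sigma_0$-orthonormal basis $(u_i)$ of $T_xM$ such that $(e^{r_i}u_i)$ is $\sigma$-orthonormal, with $r_1\ge\dots\ge r_d$. Then $\sum r_i=0$ and $|r|=R$, so $r_1-r_d\ge R/\sqrt d$. Define $a_i=a_i(g)$ by
$$a_1+\dots+a_p=\log\operatorname{Jac}_{\sigma_0}\big(Dg(x)\,|\operatorname{span}(u_1,\dots,u_p)\big).$$
As a map from $(T_xM,\sigma)$ to $(T_{gx}M,\sigma_0)$, the derivative $Dg(x)$ is triangular in suitable orthonormal bases, with diagonal entries $e^{a_i+r_i}$. By (F3), summation by parts and $\sum a_i=0$,
$$|S_0|^2-R^2\ge2\sum_ia_ir_i=2\sum_{p<d}(r_p-r_{p+1})(a_1+\dots+a_p).$$
By uniform expansion, the $\tilde\mu_0$-integral of the right side is at least $2\kappa_0R/\sqrt d$.

Let $D_1$ bound $\operatorname{dist}(g^*\sigma_0,\sigma_0)$ on $\operatorname{supp}\mu_0$. Then $kD_1$ bounds it on $\operatorname{supp}\mu_0^{*k}$. Integrating (3.2) against $\tilde\mu_0$ and using (3.1) gives $0\ge2\kappa_0R/\sqrt d-2D_1^2$. Hence $R\le R_0:=\sqrt d\,D_1^2/\kappa_0$.

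For $(\sigma,\mu_0)$, the integral in (3) is therefore at least $k\kappa_0-O(R_0)$. Fix $k$ so that this exceeds $2$. The integral in (2) vanishes, and the one in (1) has norm at most $\lambda R_0$, which is below $\delta$ for small $\lambda$. By compactness, the three inequalities survive small changes of $\mu_0$ and $C^0$-small changes of $\sigma$.

It remains to approximate $\sigma$ by an induced metric, for which we use Nash's twisting trick [N]. Take finitely many charts $\phi_i=(\phi_{i,l})_l$ whose Euclidean metrics are close to $\sigma$, and smooth $\chi_i$ supported in them with $\sum\chi_i^2=1$. The map with complex coordinates $\rho\chi_i\exp(\sqrt{-1}\,\phi_{i,l}/\rho)$ induces the metric $\sum_{i,l}\chi_i^2\,d\phi_{i,l}^2+O(\rho^2)$. Append $\rho$ times any embedding, and take $\rho$ small. ∎

Properties (2) and (3) imply a form of irreducibility.

**Lemma 3.3.** *Let $S$ be a random symmetric $d\times d$ matrix with $|S|\le C$, $\mathbb E|\operatorname{tr}S|\le1$, and $\mathbb E\log\operatorname{Jac}(e^S|V)\ge1$ for all proper $V$. Then every symmetric matrix $\Sigma$ satisfies $\mathbb E|[S,\Sigma]|^2\ge c|\Sigma^\circ|^2$, where $c=c(d,C)>0$.*

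*Proof.* The admissible laws of $S$ form a compact set, and we may assume $\Sigma=\Sigma^\circ$ has norm one. So it suffices to show that such a $\Sigma$ cannot commute with $S$ almost surely. If it did, $S$ would preserve a proper eigenspace $V$ of $\Sigma$, and also $V^\perp$. Then $\operatorname{tr}S=\log\operatorname{Jac}(e^S|V)+\log\operatorname{Jac}(e^S|V^\perp)$ would have mean at least $2$. ∎

## 4. Initial dimension: Proof of Proposition 2.2

Inequality (4.1) and the functions $f_n$ below come from [BH1, §5] and [BZ, §4]. A pigeonhole argument replaces the use of the inverse walk in [BZ].

Let $s=s_0$. Lemma 3.1 for lines, with uniform differentiability on compact sets of maps, gives $q<1$ and $C$ such that, if $\mathcal U$ is small,
$$\int d_M(gx,gy)^{-s}\,d\mu^{*n_0}(g)\le q\,d_M(x,y)^{-s}+C.$$
By iteration, $\limsup_n\int d_M(gx,gy)^{-s}\,d\mu^{*n}(g)=O(1)$ for all $x\ne y$.

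Let $\nu$ be a probability measure and $B$ a ball of radius $r$. By Cauchy–Schwarz,
$$(\mu^{*n}*\nu)(B)^2\le\iint\mu^{*n}\{g:d_M(gx,gy)<2r\}\,d\nu(x)\,d\nu(y).$$
Applying Markov's inequality and Fatou's lemma off the diagonal, we get
$$\limsup_n\ (\mu^{*n}*\nu)(B)^2\le Cr^s+\max_y\nu(\{y\}).\tag{4.1}$$

Put $f_n(x)=\max_y(\mu^{*n}*\delta_x)(\{y\})$, an upper semicontinuous function. Conditioning on the last step gives $f_{n+1}\le f_n$, and conditioning on the first gives $f_{n+1}\le T_\mu f_n$. So $f=\lim f_n$ exists and $f\le T_\mu f$.

*For each $\varepsilon>0$, the set $\{f\ge\varepsilon\}$ is finite.* Choose $r$ and an integer $l$ with $Cr^s+1/l<\varepsilon^2$. Cover $M$ by $N$ balls of radius $r$, and suppose the set contains $lN$ points. For each $n$ and each such point $x$, one of the balls has $\mu^{*n}*\delta_x$-mass at least $\varepsilon$. Hence $l$ of the points share a ball. The same points and the same ball occur for infinitely many $n$. The uniform measure on these $l$ points contradicts (4.1).

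Since $f\ge1/l$ on an orbit of cardinality $l$, there are at most countably many finite orbits.

Suppose $f(x)>0$. Then $f$ attains its maximum over $\Gamma_\mu x$, on a finite set $F$. As $f\le T_\mu f$, we have $gF\subset F$ for $\mu$-almost every $g$. Hence $gF=F$ for all $g\in\operatorname{supp}\mu$, and $\Gamma_\mu x=F$ is finite.

So if $\Gamma_\mu x$ is infinite, then $f_j(x)\to0$. Apply (4.1) to $\mu^{*j}*\delta_x$ and let $j\to\infty$. Every limit point of $\mu^{*n}*\delta_x$ gives mass $O(r^{s/2})$ to balls of radius $r$. ∎

## 5. Entropy under Gaussian noise

This section involves no dynamics.

### 5.1. Definitions

Let $X$ be a bounded random vector with law $\nu$ in a Euclidean space. Let $Z$ be an independent standard Gaussian vector, whose law and density we both call $\gamma$. Let $p$ be the density of $Y=X+Z$. Writing $v=X-x'$, set
$$\iota(X,Z)=\log\frac{\gamma(Z)}{p(Y)}=-\log\int e^{-Z\cdot v-|v|^2/2}\,d\nu(x'),\qquad I(X)=\mathbb E\,\iota(X,Z).$$
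Note that $\iota$ depends on the law of $X$ as well as on its value. The number $I(X)$ is the mutual information of $X$ and $Y$, a smooth version of the entropy of $\nu$ at scale one.

Integrating in $Z$ gives $\mathbb Ee^{-\iota}=1$. Jensen's inequality on $\{|v|\le1\}$ gives $\iota\le-\log\nu\{|v|\le1\}+Z\cdot\bar v+\frac12$, where $\bar v$ depends only on $X$ and $|\bar v|\le1$. Consequently, in any dimension,
$$\mathbb Ee^{-\iota}=1,\qquad\mathbb E\big[e^\iota\,\nu\{|v|\le1\}\big]\le e,\qquad0\le I(X)\le\operatorname{Ent}(\nu,\mathcal A)+\tfrac12.\tag{5.1}$$
Here $\operatorname{Ent}$ is Shannon entropy, and $\mathcal A$ is any partition into sets of diameter at most $1$.

Brackets $\langle\cdot\rangle$ denote integration in $x'$ against $e^{\iota-Z\cdot v-|v|^2/2}\,d\nu(x')$, which is the conditional law of $X$ given $Y$. Under this measure, $Z'=Z+v$ has the conditional law of $Z$ given $Y$. We call this law $\pi$, its mean $m=m(Y)$, and its covariance matrix $\Sigma=\Sigma(Y)$. If $\nu$ is a point mass, then $\pi=\delta_Z$. If $\nu$ is, formally, Lebesgue measure, then $\pi=\gamma$.

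We have $\mathbb E\pi=\gamma$. So under $\mathbb E\langle\cdot\rangle$ both $Z$ and $Z'$ are standard Gaussian, and *all moments of $v$, $m$ and $\Sigma$ are bounded independently of $\nu$*. Differentiating $p$, and using $\mathbb E\pi=\gamma$ again, we find
$$m=-\nabla\log p,\qquad\Sigma=\mathrm{Id}+\nabla^2\log p,\qquad\mathbb E\Sigma+\mathbb E\,mm^{\mathsf T}=\mathrm{Id}.\tag{5.2}$$
Since $X$ is bounded, $p$ has Gaussian decay and the derivatives of $\log p$ grow at most linearly. This justifies the integrations by parts below.

### 5.2. Two identities

For the rest of the section, $X$ takes values in $\mathbb R^d$. The last term of each identity is a derivative in the scale $t$, so it disappears on averaging over scales.

**Lemma 5.1** (Convexity). *Let $S$ be symmetric, and let $I,m,\Sigma$ be attached to $e^te^{\theta S}X$. Then $\partial_tI=d-\mathbb E|m|^2$, $\ \partial_\theta I=\mathbb E\operatorname{tr}(S\Sigma)$, and*
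$$\partial_\theta^2I=\mathbb E|[S,\Sigma]|^2+\partial_t\,\mathbb E\operatorname{tr}(S^2\Sigma).$$
*Moreover $\|\partial_\theta\Sigma\|_{L^2}\le C_d|S|$, the derivative being taken with $X$ and $Z$ fixed.*

*Proof.* We may assume $S=\operatorname{diag}(s_i)$. For $b\in\mathbb R^d$ put $\tau_i=e^{-2b_i}$, and let $P$ be the density of $X+(\sqrt{\tau_i}Z_i)_i$. Then $\partial_{\tau_i}P=\frac12\partial_i^2P$, and
$$I(e^{\operatorname{diag}b}X)=-\int P\log P+\sum_ib_i+\text{const}.$$
Let $F_i=\int(\partial_iP)^2/P$. The heat equation gives $\partial_{\tau_i}\big(-\int P\log P\big)=\frac12F_i$, and
$$\Big(\partial_{\tau_j}-\tfrac12\partial_j^2\Big)\frac{(\partial_iP)^2}{P}=-P\,(\partial_i\partial_j\log P)^2.$$
Integrate this and rescale. By (5.2) we obtain $\tau_iF_i=\mathbb Em_i^2=1-\mathbb E\Sigma_{ii}$ and $\tau_i\tau_j\partial_{\tau_j}F_i=-\mathbb E(\delta_{ij}-\Sigma_{ij})^2$. As $\partial_{b_i}=-2\tau_i\partial_{\tau_i}$,
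$$\partial_{b_i}I=\mathbb E\Sigma_{ii},\qquad\partial_{b_j}\mathbb E\Sigma_{ii}=2\,\mathbb E(\delta_{ij}\Sigma_{ii}-\Sigma_{ij}^2).\tag{5.3}$$
Now take $b_i=t+\theta s_i$. The first derivatives follow, and
$$\partial_\theta^2I-\partial_t\,\mathbb E\operatorname{tr}(S^2\Sigma)=2\,\mathbb E\sum_{i,j}(s_i^2-s_is_j)\Sigma_{ij}^2=\mathbb E\sum_{i,j}(s_i-s_j)^2\Sigma_{ij}^2=\mathbb E|[S,\Sigma]|^2.$$

Finally, $\partial_\theta v=Sv$. So for a polynomial $f=f(Z')$,
$$\partial_\theta\langle f\rangle=\langle\nabla f\cdot Sv\rangle-\langle f\,Z'\!\cdot Sv\rangle+\langle f\rangle\langle Z'\!\cdot Sv\rangle.$$
The uniform moment bounds give the estimate for $\partial_\theta\Sigma$. ∎

**Lemma 5.2.** *If $m,\Sigma$ are attached to $e^tX$, then*
$$\frac{d-1}{d}\,\mathbb E\big[|m|^2\operatorname{tr}\Sigma\big]=\mathbb E[m\cdot\Sigma^\circ m]+d\,\mathbb E|\Sigma^\circ|^2+\frac{d-1}2\,\partial_t\,\mathbb E\operatorname{tr}\Sigma.$$

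*Proof.* Consider the matrix field
$$A=(\operatorname{tr}\Sigma)\mathrm{Id}-\Sigma=\tfrac{d-1}d(\operatorname{tr}\Sigma)\mathrm{Id}-\Sigma^\circ=(d-1)\Sigma-d\,\Sigma^\circ.$$
Since $\Sigma$ is a Hessian, the columns of $A$ are divergence-free. Integration by parts and (5.2) give
$$\mathbb E[m\cdot Am]=\mathbb E\operatorname{div}(Am)=\mathbb E\operatorname{tr}\big(A(\mathrm{Id}-\Sigma)\big)=(d-1)\,\mathbb E\operatorname{tr}(\Sigma-\Sigma^2)+d\,\mathbb E|\Sigma^\circ|^2.$$
By (5.3), $2\,\mathbb E\operatorname{tr}(\Sigma-\Sigma^2)=\partial_t\,\mathbb E\operatorname{tr}\Sigma$. ∎

### 5.3. A dichotomy

We now allow the law of $X$ to depend on a random parameter, with $Z$ independent of both $X$ and the parameter. The objects $\iota,\pi,m,\Sigma$ are computed with the parameter fixed, and $\mathbb E$ also averages over it.

**Lemma 5.3.** *Consider a sequence of such data along which $\mathbb E[|m|^2\operatorname{tr}\Sigma]\to0$. Under any subsequential limit of the laws of $(Z,\pi)$, almost surely $\pi=\delta_Z$ or $\pi=\gamma$. Moreover:*

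1. *If $S$ is a uniformly bounded symmetric matrix depending on the parameter, and $\mathbb E|\operatorname{tr}S|\to0$, then $\mathbb E\big(\iota(e^SX,Z)-\iota(X,Z)\big)^+\to0$.*
2. *If $\lim_{r\to0}\limsup\mathbb P\big(\pi(B_r(Z))>\frac12\big)=0$, the inner limit being along the sequence, then $\mathbb E|m|^2\to0$.*

*Proof.* The sets $\{\pi:\int e^{|z|^2/4}d\pi\le K\}$ are weakly compact and have probability at least $1-2^{d/2}/K$. So the laws of $(Z,\pi)$ are tight. On these sets, the Laplace transform $\Lambda(y)=\int e^{-y\cdot z}d\pi(z)$ and its derivatives depend continuously on $\pi$. Since $p(Y+y)=p(Y)e^{-|y|^2/2}\Lambda(y)$, we have
$$m(Y+y)=y-\nabla\log\Lambda(y),\qquad\Sigma(Y+y)=\nabla^2\log\Lambda(y).$$
Let $F=|m|(\operatorname{tr}\Sigma)^{1/2}$. For fixed $y$, translating $Z$ gives
$$\mathbb EF(Y+y)=\mathbb E\big[F(Y)e^{y\cdot Z-|y|^2/2}\big]\le e^{|y|^2/2}\|F(Y)\|_{L^2}\to0.$$
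So under a limit law, almost surely,
$$|y-\nabla\log\Lambda(y)|^2\,\operatorname{tr}\nabla^2\log\Lambda(y)=0$$
for all rational $y$, hence for all $y$. If $\pi$ is not a point mass, the second factor is positive everywhere. Then $\Lambda(y)=e^{|y|^2/2}$ and $\pi=\gamma$. If $\pi$ is a point mass, it is $\delta_Z$, because the property that $Z$ has conditional law $\pi$ given $\pi$ passes to limits.

For (1), write
$$\iota(e^SX,Z)-\iota(X,Z)=-\log\int\frac{\gamma(Z+e^S(z-Z))}{\gamma(z)}\,d\pi(z).$$
This is an upper semicontinuous function of $(Z,\pi,S)$. It equals $0$ if $\pi=\delta_Z$ and $\operatorname{tr}S$ if $\pi=\gamma$, so it vanishes under every limit law of $(Z,\pi,S)$. Its positive part therefore tends to $0$ in probability. By Jensen's inequality that positive part is at most $\frac12\langle|Z+e^Sv|^2\rangle$, which is bounded in $L^2$. This proves (1).

For (2), the set $\{\pi(B_r(Z))>\frac12\}$ is open and contains $\{\pi=\delta_Z\}$. Hence $\pi=\gamma$ under every limit law. So $m\to0$ in probability, and $m$ is bounded in $L^4$. ∎

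## 6. Large dimension: Proof of Proposition 2.4

Replacing $\mu_0,\mu,\mathcal K$ by their $n_0$-th powers, we assume $n_0=1$. Take $k$ and $C_0$ from Proposition 3.2. For $\delta\in(0,\frac12)$, we view $M$ inside $\mathbb R^N$ through the embedding given there. Implicit constants in this section may depend on $\alpha$, but not on $\delta$ or $N$.

### 6.1. Linearization at small scales

Let $\mathcal K'$ be the compact set of products of at most $k$ elements of $\mathcal K$, including the identity. Take a finite smooth partition of unity $(\chi_i)$ and points $x_i\in\operatorname{supp}\chi_i$. Let $\Pi_i:\mathbb R^N\to T_{x_i}M\simeq\mathbb R^d$ be the orthogonal projection.

For $g\in\mathcal K'$, we regard $S(g,x_i)$ as a symmetric $d\times d$ matrix, of norm $O(1)$. Choose $R_{g,i}\in\mathrm O(N)$, measurably in $g$ and with $R_{\mathrm{id},i}=\mathrm{Id}$, such that
$$Dg(x_i)\Pi_i^*=R_{g,i}\,\Pi_i^*\,e^{S(g,x_i)}.$$

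Let $X\in M$ have law $\nu$, and draw an index $\xi$ with $\mathbb P(\xi=i\mid X)=\chi_i(X)$. Let $Z$ be an independent standard Gaussian vector in $\mathbb R^N$. Each of $R_{g,\xi}Z$ and $\Pi_\xi Z$ is standard Gaussian and independent of $(X,\xi)$. Put $W=\Pi_\xi X$ and
$$\iota^g=\iota\big(e^tgX,\ R_{g,\xi}Z\big),\qquad\ell^g=\iota\big(e^te^{S(g,x_\xi)}W,\ \Pi_\xi Z\big).$$
The global quantity $\iota^g$ is computed from the full law of $X$. Its linear model $\ell^g$ is computed from the conditional law of $X$ given $\xi$. We omit the superscript when $g=\mathrm{id}$.

**Lemma 6.1.** *If the partition is fine enough, and $t$ is then large enough, all $\nu$ and all $g\in\mathcal K'$ satisfy*
$$\mathbb E\Big|\iota^g-\ell^g-\log\frac{\chi_\xi(X)}{\nu(\chi_\xi)}\Big|\le\delta.$$

*Proof.* Let $\tilde\iota^g$ be defined like $\iota^g$, but from the conditional law given $\xi$.

First fix $\xi=i$. For $x'\in\operatorname{supp}\chi_i$, put $v=e^t(gX-gx')$ and $w=e^te^{S(g,x_i)}\Pi_i(X-x')$. Given $\varepsilon\in(0,1)$, uniform continuity of the derivatives gives
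$$|v-R_{g,i}\Pi_i^*w|\le\varepsilon|w|\tag{6.1}$$
if the partition is fine. The exponents in the integrals defining $\tilde\iota^g$ and $\ell^g$ then differ by at most $\varepsilon G$, where $G=|w|(|Z|+2|w|)$. Using the brackets of the linear model, Jensen's inequality gives
$$\mathbb E|\tilde\iota^g-\ell^g|\le\log\mathbb E\langle e^{\varepsilon G}\rangle.$$
Under $\mathbb E\langle\cdot\rangle$, the vector $w$ is a difference of two standard Gaussian vectors. So the right side is at most $\delta/2$ when $\varepsilon$ is small in terms of $\delta$ and $N$. This fixes the partition.

Next discard the indices with $\nu(\chi_i)=0$. Put $a_i=\chi_i(X)$ and $b_i=\mathbb E[a_i\mid e^tgX+R_{g,\xi}Z]$. By definition, $\iota^g-\tilde\iota^g=\log(b_\xi/\nu(\chi_\xi))$. It remains to bound
$$\mathbb E|\log(a_\xi/b_\xi)|=\sum_i\mathbb E\big[a_i|\log(a_i/b_i)|\big].$$
For $a,b\in(0,1]$ we have $a|\log(a/b)|\le|a-b|+\sqrt{(a/b)|a-b|}$, because $\log(1+y)\le\min(y,\sqrt y)$ for $y\ge0$. Also $\mathbb E[a_i/b_i]=1$ and, with the global brackets,
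$$\mathbb E|a_i-b_i|\le\operatorname{Lip}(\chi_i\circ g^{-1})\,e^{-t}\,\mathbb E\langle|v|\rangle.$$
This tends to $0$ as $t\to\infty$, uniformly in $\nu$ and $g$. Cauchy–Schwarz finishes the proof. ∎

### 6.2. Proof of Proposition 2.4

Let $\mu\in\mathcal U_\delta$ and $\nu\in\Omega$. Let $L\ge1/\delta$ be large in terms of $\delta$, $\alpha$ and the Frostman constant of $\Omega$. Put $n=\lceil L/\sqrt\delta\rceil$.

Let $g_1,g_2,\dots$ be independent with law $\mu$, and let $\nu_j=(g_j\cdots g_1)_*\nu$. Draw $t$ uniformly in $[\delta L,L]$, independently, and perform the construction of §6.1 for the random measure $\nu_j$. We write $\mathbb E_j$ for the resulting expectation, and $\mathbb E=\frac1n\sum_{0\le j<n}\mathbb E_j$.

For each $t$, fix a partition $\mathcal A_t$ of $M$ into cells of $d_M$-diameter at most $e^{-t}/C_0$ and volume at least $ce^{-dt}$. The Voronoi cells of a maximal separated set will do. By (5.1),
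$$I(e^tX)\le\operatorname{Ent}(\nu_j,\mathcal A_t)+\tfrac12\le dt+O(1).\tag{6.2}$$
So the entropy deficit $\Delta_j=\mathbb E_j[dt-\iota]$ satisfies $-O(1)\le\Delta_j\le dL$.

**Claim.** *$\Delta_n/L\to0$ as $\delta\to0$, uniformly in all the other choices.*

It suffices to prove this along an arbitrary sequence of choices with $\delta\to0$. Limits and $o(\cdot)$ in Steps 1–4 refer to this sequence.

**Step 1: the conditional covariance is almost scalar.** Put $\Phi_j=\Delta_j+k^{-2}(\Delta_j+\dots+\Delta_{j+k-1})$ and $\tilde\mu=\mu+k^{-2}\mu^{*k}$. By Lemma 6.1,
$$\Phi_j-\Phi_{j+1}=\int\mathbb E_j[\iota^g-\iota]\,d\tilde\mu(g)=\int\mathbb E_j[\ell^g-\ell]\,d\tilde\mu(g)+O(\delta).$$
Write $S=S(g,x_\xi)$. Let $\Sigma_\theta$ be the covariance attached to $e^te^{\theta S}W$, given $\nu_j$, $t$ and $\xi$. Let $\pi,m,\Sigma$ refer to $\theta=0$.

Apply Taylor's formula in $\theta$ and Lemma 5.1. The $t$-derivative averages to $O(1/L)$, so for fixed $g$,
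$$\mathbb E_j[\ell^g-\ell]=\mathbb E_j\operatorname{tr}(S\Sigma)+\int_0^1(1-\theta)\,\mathbb E_j|[S,\Sigma_\theta]|^2\,d\theta+O(1/L).$$
As $\Sigma$ does not depend on $g$, Proposition 3.2(1) shows that the first term has $\tilde\mu$-integral $O(\delta)$.

From now on $g$ is random with law $\mu^{*k}$, independent of everything else, and expectations include it. We have shown that
$$\Phi_j-\Phi_{j+1}\ge k^{-2}\int_0^1(1-\theta)\,\mathbb E_j|[S,\Sigma_\theta]|^2\,d\theta-O(\delta).\tag{6.3}$$
Averaging over $j<n$ gives $\int_0^1(1-\theta)\,\mathbb E|[S,\Sigma_\theta]|^2\,d\theta=O(\sqrt\delta)$. By Lemma 5.1, $\theta\mapsto\Sigma_\theta$ is uniformly Lipschitz in $L^2$. Hence $\mathbb E|[S,\Sigma]|^2\to0$. Lemma 3.3, applied to the average over $g$, gives $\mathbb E|\Sigma^\circ|^2\to0$.

Now average Lemma 5.2 over $t$. Since $d\ge2$ and $m$ is bounded in $L^4$, we get $\mathbb E[|m|^2\operatorname{tr}\Sigma]\to0$. So Lemma 5.3 applies to $e^tW$, with parameter $(j,\nu_j,t,\xi,g)$. Its part (1), with Proposition 3.2(2) and Lemma 6.1, yields
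$$\mathbb E(\iota^g-\iota)^+\to0.\tag{6.4}$$

**Step 2: a normalized local energy is tight.** By Proposition 3.2(3) for lines and the proof of Lemma 3.1, there are $s\in(0,\alpha)$ and $q\in(0,1)$, independent of $\delta$, such that for large $L$,
$$\int|gx-gy|^{-s}\,d\mu^{*k}(g)\le q\,|x-y|^{-s}\qquad\text{whenever }0<|x-y|\le e^{-\delta L}.\tag{6.5}$$
With $v^g=e^t(gX-gx')$, define
$$U^g=\int_{|v^g|\le1}|v^g|^{-s}\,d\nu_j(x'),\qquad Q^g=e^{\iota^g}U^g.$$
Again we omit the superscript for the identity.

Fix $\varepsilon\in(0,1)$ and set $\mathcal E_j=\mathbb E_j\log(1+\varepsilon Q)\ge0$. Then $\mathcal E_{j+k}=\mathbb E_j\log(1+\varepsilon Q^g)$. Writing $1+Q=e^\iota(e^{-\iota}+U)$ and using (5.1), we find
$$\mathcal E_j\le\mathbb E_j\iota+\log(1+\mathbb E_jU).$$
As $s<\alpha$, the energy $\iint|x-y|^{-s}d\nu\,d\nu$ is bounded in terms of the embedding and the Frostman constant. So every $\mathcal E_j$ is finite, and $\mathcal E_j=O(L)$ for $j<k$ when $L$ is large. By telescoping,
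$$\mathbb E\log(1+\varepsilon Q^g)\ge\mathbb E\log(1+\varepsilon Q)-O(\sqrt\delta).\tag{6.6}$$

For an upper bound, put $\tilde U=\int_{|v|\le1}|v^g|^{-s}\,d\nu_j(x')$. When $L$ is large, $|v^g|\le1$ implies $|v|\le C|v^g|$. Splitting according to whether $|v|\le1$, we get $U^g\le\tilde U+C\,\nu_j\{|v^g|\le1\}$. Therefore
$$\log(1+\varepsilon Q^g)\le\log(1+\varepsilon e^\iota\tilde U)+(\iota^g-\iota)^++C\varepsilon\,e^{\iota^g}\nu_j\{|v^g|\le1\}.$$
We bound the means of the three terms by (6.5) with Jensen's inequality in $g$, by (6.4), and by (5.1), respectively:
$$\mathbb E\log(1+\varepsilon Q^g)\le\mathbb E\log(1+q\varepsilon Q)+o(1)+O(\varepsilon).$$
Compare this with (6.6). The ratio $(1+\varepsilon Q)/(1+q\varepsilon Q)$ is always at least $1$, and is at least $2/(1+q)$ when $\varepsilon Q\ge1$. Hence
$$\limsup\mathbb P(Q\ge1/\varepsilon)=O(\varepsilon).\tag{6.7}$$

**Step 3: point masses do not occur.** Let $r\le\frac12$. If $x'\in\operatorname{supp}\chi_\xi$ and $|\Pi_\xi v|<r$, then $|v|<2r$ by (6.1). The $\nu_j$-mass of such $x'$ is thus at most $(2r)^sU$. By the definition of $\pi$,
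$$\pi(B_r(\Pi_\xi Z))\le e^{|\Pi_\xi Z|}\,(2r)^s\,U\,e^\ell\,\frac{\chi_\xi(X)}{\nu_j(\chi_\xi)}\Big(1+\frac{e^{-t}\operatorname{Lip}(\chi_\xi)}{\chi_\xi(X)}\Big).$$
The last fraction has mean at most $e^{-\delta L}\sum_i\operatorname{Lip}(\chi_i)$, which is at most $\delta$ for large $L$. By Lemma 6.1, the right side is therefore $e^{|\Pi_\xi Z|}(2r)^sQ$ times a factor that tends to $1$ in probability. So (6.7) verifies the hypothesis of Lemma 5.3(2), and
$$\mathbb E|m|^2\to0.$$

**Step 4: proof of the Claim.** By Jensen's inequality, $\log(\chi_\xi(X)/\nu_j(\chi_\xi))$ has nonnegative mean. So $\mathbb E\iota\ge\mathbb E\ell-\delta$ by Lemma 6.1. Integrate the formula for $\partial_tI(e^tW)$ in Lemma 5.1 from $\delta L$ to $t$, and use $I\ge0$. This gives
$$\frac1n\sum_{j<n}\Delta_j\le d\delta L+L\,\mathbb E|m|^2+\delta=o(L).$$
Since $|\Delta_j|=O(L)$ and $n\to\infty$, we also have $\frac1n\sum_{j<n}\Phi_j\le o(L)$. By (6.3), $\Phi_n\le\Phi_j+O(\delta n)$ for every $j<n$, and $\delta n=o(L)$. Hence $\Delta_n\le\Phi_n+O(1)\le o(L)$, which proves the Claim.

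**Conclusion.** Fix $\delta$, depending on $\alpha$ and $\beta$, so that $\Delta_n\le\beta L/10$ always holds. Let $\mathcal U\subset\mathcal U_\delta$. The mean of the random measure $\nu_n$ is $\mu^{*n}*\nu$. By (6.2) and the concavity of entropy, some $t\in[L/2,L]$ satisfies
$$\operatorname{Ent}(\mu^{*n}*\nu,\mathcal A_t)\ge dt-\beta L/5-O(1).$$
There are at most $e^{dt-\beta L/2}$ cells of mass greater than $e^{\beta L/2-dt}$. If their total mass is $\omega$, the entropy is at most $dt-\omega\beta L/2+O(1)$. So $\omega\le\frac12$ for large $L$.

Redistribute the mass of each remaining cell uniformly over that cell. This moves mass by at most $e^{-L/2}$, and produces a density $u\le Ce^{\beta L/2}\le e^{\beta L}$ of integral at least $\frac12$. Thus $\mu^{*n}*\nu$ is $(\beta,L)$-spread. ∎

## 7. From large dimension to equidistribution: Proof of Proposition 2.5

### 7.1. Spectral estimates

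Fix $s\in(0,s_0/2]$. For an open subset $E$ of $M$ or of $\mathbb R^d$, put
$$[f]_E^2=\iint_{E\times E}\frac{|f(x)-f(y)|^2}{\operatorname{dist}(x,y)^{d+2s}}\,dx\,dy.$$
We abbreviate $[f]=[f]_M$ and $\|f\|_*=\|f-\mathrm{vol}(f)\|_2$, so that $\|f\|_*\le C[f]$. We use the following standard facts [DPV].

- The expression $\|f\|_2+[f]$ is a norm defining $H^s(M)$, and $H^s(M)$ embeds compactly in $L^2$.
- One has $[F]^2_{\mathbb R^d}=c_{d,s}\int|\zeta|^{2s}|\hat F(\zeta)|^2\,d\zeta$.
- If $\chi:\mathbb R^d\to[0,1]$ is Lipschitz with compact support in $E$, then $[\chi F]^2_{\mathbb R^d}\le2[F]_E^2+C\|F\|^2_{L^2(E)}$. Here $C$ depends only on $d$, $s$, $\operatorname{Lip}\chi$ and $\operatorname{dist}(\operatorname{supp}\chi,\partial E)$.

By change of variables, $T_\mu$ is bounded for both $\|\cdot\|_2$ and $[\cdot]$, uniformly in $\mu$. The next inequality is a version of the one due to DeWitt–Dolgopyat [DD]. We prove it directly in regularity $C^1$.

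**Lemma 7.1.** *There are $k$ and $C$ such that $[T_\mu^kf]\le\frac12[f]+C\|f\|_*$ for all $f\in H^s(M)$, if $\mathcal U$ is small in terms of $s$.*

*Proof.* Let $\varepsilon>0$. Let $g$ have law $\mu^{*k}$, and write $A=Dg(x)$. For a covector $\zeta\ne0$ at $x$, put $w_g(\zeta)=|\det A|\,|\zeta\circ A^{-1}|^{2s}$. We have
$$|\zeta\circ A^{-1}|=|\zeta|\operatorname{Jac}(A|\ker\zeta)/|\det A|.$$
By Lemma 3.1 for hyperplanes, we can choose $k$ and then $\mathcal U$ so that $\mathbb E[|\zeta|^{2s}/w_g(\zeta)]\le\varepsilon$ for all $x$ and $\zeta$.

For functions $F_g$ on $T_xM$, Cauchy–Schwarz then gives $|\zeta|^{2s}|\mathbb E\hat F_g(\zeta)|^2\le\varepsilon\,\mathbb E[w_g(\zeta)|\hat F_g(\zeta)|^2]$. Integrating in $\zeta$, we obtain
$$[\mathbb EF_g]^2_{T_xM}\le\varepsilon\,\mathbb E\,[F_g\circ A^{-1}]^2_{T_{gx}M}.\tag{7.1}$$

Let $(x_i)$ be a maximal $r$-separated set. Identify $B_i=B_{4r}(x_i)$ with a ball of $T_{x_i}M$ by the exponential map, and write $A_i=Dg(x_i)$. Take $r$ so small that the exponential maps on these balls, and the maps $g\circ A_i^{-1}:A_iB_i\to gB_i$ for all $g\in\mathcal K^k$, are $2$-bi-Lipschitz. Let $\chi_i$ be a cutoff equal to $1$ on $B_{2r}(x_i)$ and supported in $B_{3r}(x_i)$. Below, $C_1$ depends only on $M$, while $C$ may depend on $k$ and $r$.

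Any two points at distance less than $r$ lie in a common ball $B_{2r}(x_i)$. Hence
$$[T_\mu^kf]^2\le C_1\sum_i[\chi_iT_\mu^kf]^2_{T_{x_i}M}+C\|f\|_2^2.$$
Apply (7.1) to $F_g=\chi_i\cdot(f\circ g)$. The cutoff inequality and the bi-Lipschitz change of variables give
$$[F_g\circ A_i^{-1}]^2_{T_{gx_i}M}\le C_1[f]^2_{gB_i}+C\|f\|_2^2.$$
For each $g$, the sets $gB_i$ have multiplicity at most $C_1$. Therefore $[T_\mu^kf]^2\le C_1^3\varepsilon[f]^2+C\|f\|_2^2$. Take $\varepsilon=1/(4C_1^3)$ and apply this to $f-\mathrm{vol}(f)$. ∎

**Lemma 7.2.** *There are $C,c>0$ such that $[T_\mu^nf]\le Ce^{-cn}[f]$ for all $n$ and all $f\in H^s(M)$, if $\mathcal U$ is small in terms of $s$.*

*Proof.* We follow the outline in [BZ, §7], starting with $T=T_{\mu_0}$. We need the following case of Hennion's criterion [Hen]. If $T$ is bounded on $H^s$, has norm at most $1$ on $L^2$, and satisfies $\|T^kf\|_{H^s}\le\frac12\|f\|_{H^s}+C\|f\|_2$, then its essential spectral radius on $H^s$ is less than $1$. By Lemma 7.1 this applies. So outside some disc of radius less than $1$, the spectrum of $T$ consists of finitely many eigenvalues of finite multiplicity. They all have modulus at most $1$.

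Suppose $Tf=\lambda f$ with $|\lambda|=1$ and $f\ne0$. By strict convexity of $L^2$, $f\circ g=\lambda f$ for $\mu_0$-almost every $g$. For $j\ge1$, the map $z\mapsto z^j/|z|^{j-1}$ is Lipschitz, so $f^j/|f|^{j-1}$ is an eigenfunction in $H^s$ with eigenvalue $\lambda^j$. Hence $\lambda$ is a root of unity, and total ergodicity makes $f$ constant. It follows that $T$ has spectral radius less than $1$ on the invariant subspace of mean-zero functions. This proves the lemma for $\mu_0$.

The passage to $\mu$ is a simple case of the Keller–Liverani argument [KL]. Iterating Lemma 7.1 gives
$$[T_\mu^{kl}f]\le2^{-l}[f]+C\sum_{j<l}2^{j+1-l}\|T_\mu^{kj}f\|_*.$$
Fix $l$ so large that, for $\mu=\mu_0$, the right side is at most $\frac14[f]$ for all $f$. For fixed $f$ and $j$, the map $\mu\mapsto T_\mu^{kj}f\in L^2$ is continuous, because $g\mapsto f\circ g$ is. This continuity is uniform over $\{f:[f]\le1,\ \mathrm{vol}(f)=0\}$, which is relatively compact in $L^2$. So $[T_\mu^{kl}f]\le\frac12[f]$ for all $\mu$ near $\mu_0$. ∎

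### 7.2. Equidistribution

Since $T_\mu$ fixes constants,
$$|\mathrm{vol}(T_\mu^{n+1}f)-\mathrm{vol}(T_\mu^nf)|\le C\|T_\mu^nf\|_*\le Ce^{-cn}[f].$$
So $\mu^{*n}*\mathrm{vol}$ converges to a stationary probability measure $\Upsilon_\mu$, and all smooth $f$ satisfy
$$\|T_\mu^nf-\Upsilon_\mu(f)\|_2\le Ce^{-cn}[f].\tag{7.2}$$
The case $n=0$ shows that $\Upsilon_\mu\in H^{-s}(M)$. The definition of $\Upsilon_\mu$ does not involve $s$, which can be taken arbitrarily small, so the last assertion of Proposition 2.5 follows. The measure $\Upsilon_\mu$ has no atoms, because a bump function of height $1$ and radius $r$ has $H^s$-norm $O(r^{d/2-s})$.

We finish with the usual smoothing argument, as in [BZ, KK]. Fix $s=s_0/2$. Choose $a>0$ such that all maps in $\mathcal K$ are $e^{1/(4a)}$-Lipschitz, and put $\beta=ca/2$. Let $\nu_L$ be $(\beta,L)$-spread, let $n=\lfloor aL\rfloor$, and let $f\ge0$ be smooth. By Definition 2.3 and (7.2),
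$$\nu_L(T_\mu^nf)\ge\int u\,T_\mu^nf\,d\mathrm{vol}-e^{-L/4}\operatorname{Lip}(f)\ge\tfrac12\Upsilon_\mu(f)-Ce^{\beta L-cn}[f]-e^{-L/4}\operatorname{Lip}(f).$$
Both errors tend to $0$ as $L\to\infty$. This proves Proposition 2.5, and completes the proof of Theorem 1.5. ∎

## 8. Proofs of Theorem 1.3 and the application

*Proof of Theorem 1.3.* The $C^1$ and $C^2$ topologies agree on $\mathcal K$. By Theorem 1.5, it suffices to show that $\mu_0$ is uniformly expanding. As $\psi$ is subadditive under composition, both conditions of Definition 1.2 persist when $n$ is replaced by a multiple. So they hold with a common $n$.

Complete a proper subspace $V$ to a full flag $V_0\subset\dots\subset V_d$ of $T_xM$, with $V=V_p$. Let $a_i$ be the $\mu_0^{*n}$-mean of the logarithm of the factor by which $Dg(x)$ stretches $V_i/V_{i-1}$. Then $\sum a_i=0$, and
$$a_1+\dots+a_p=\int\log\operatorname{Jac}(Dg(x)|V)\,d\mu_0^{*n}(g).$$
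The diagonal entries of a triangular matrix lie, in modulus, between its extreme singular values. Hence
$$a_j-a_i\le\int\psi(g;V_{l'},V_l)\,d\mu_0^{*n}(g)\qquad\text{whenever }i\le l,\ \ j>l',\ \ l'\le l.$$

Let $i<j$. If some $l\in d-J$ satisfies $i\le l<j$, the gap condition gives $a_i-a_j>n\kappa$. This is the case for $(i,j)=(1,d)$. Otherwise $l'<i<j\le l$ for consecutive elements $l',l$ of $d-J$, and pinching gives $a_i-a_j>-n\eta$. Therefore
$$d\,(a_1+\dots+a_p)=\sum_{i\le p<j}(a_i-a_j)\ge n\kappa-\frac{d^2}4n\eta\ge\frac34n\kappa.\qquad∎$$

*Proof of Corollary 1.1.* In a right-invariant frame, translation by $h$ has derivative $\operatorname{Ad}h$ on the Lie algebra $\mathfrak h$. For $0<p<d$, write $\bigwedge^p\mathfrak h=E_0\oplus E_1$, where $E_0$ is the space of fixed vectors and $E_1$ is invariant. Since $\mathfrak h$ is simple, $E_0$ contains no decomposable unit vector. By compactness, the $E_1$-components of such vectors are bounded away from $0$.

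Furstenberg's positivity theorem, in the uniform form of [EM, §4], says that $\int\log|hw|\,d\mu_0^{*n}(h)\to\infty$ uniformly over unit vectors $w\in E_1$. So $\mu_0$ is uniformly expanding.

A function in $L^2$ fixed by $T_{\mu_0}^k$ is invariant under the unbounded group generated by $\operatorname{supp}\mu_0^{*k}$. Such a function is constant by Moore's theorem [Z, Thm. 2.2.6]. Theorem 1.5 now applies. ∎
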